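# The inviscid limit for the Korteweg–de Vries–Burgers equation on the dissipative time scale

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the Cauchy problem
$$u_t+u_{xxx}+\epsilon|\partial_x|^{2\alpha}u-3(u^2)_x=0,\qquad u(0)=\phi\in L^2(\mathbb R),$$
where $0<\alpha\le1$, as $\epsilon\to0$ on times of order $1/\epsilon$. We show that the spectral data of the Lax operator follow an explicit decoupled system, uniformly on bounded sets of $L^2$. Every solution resolves into solitons, which obey the damping law of Ott and Sudan, and radiation, which is transported and damped linearly. The energy converges to an explicit function of $\epsilon t$, uniformly for $t\ge0$. For integrable data we also obtain the shelf of height $O(\epsilon)$ predicted by Karpman–Maslov and Kaup–Newell.

## 1 Introduction

We consider the Korteweg–de Vries–Burgers (KdV-B) equation with fractional dissipation on the line,
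$$u_t+u_{xxx}+\epsilon|\partial_x|^{2\alpha}u-3(u^2)_x=0,\qquad u(0)=\phi,\tag{1.1}$$
where $0<\epsilon,\alpha\le1$ and $u$ is real. The function $-3u$ solves the same equation with nonlinear term $+(u^2)_x$. We write $S_t^\epsilon$ for the solution map, and $S_t=S_t^0$ for that of the KdV equation.

For $\alpha=1$, Molinet and Ribaud [MR] proved global well-posedness in $H^s$ for $s>-1$, and Molinet and Vento [MV] reached $H^{-1}$. Guo and Wang [GW] treated all $\alpha$ and obtained bounds uniform in $\epsilon$ for $s>-3/4$. They deduced that $S_t^\epsilon\phi\to S_t\phi$ on every fixed time interval; see [LL] for the periodic problem. The behavior as $t\to\infty$ with $\epsilon$ fixed has been studied since [ABS].

On a fixed time interval the dissipation leaves no trace in the limit. It acts on times of order $1/\epsilon$, which are the times that interested Ott and Sudan [OS]. They argued that the soliton $Q_\beta(x)=-2\beta^2\operatorname{sech}^2(\beta x)$ keeps its shape while $\beta$ changes according to the energy balance. In the slow time $\tau=\epsilon t$ this gives
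$$\frac{d\beta}{d\tau}=-c_\alpha\beta^{1+2\alpha},\qquad c_\alpha=\tfrac12\big\||\partial_x|^\alpha\operatorname{sech}^2\big\|_{L^2}^2,\qquad c_1=\tfrac8{15}.\tag{1.2}$$
The flow of (1.2) is $B_\tau(\beta)=\beta(1+2\alpha c_\alpha\beta^{2\alpha}\tau)^{-1/2\alpha}$. Karpman and Maslov [KM] and Kaup and Newell [KN] then developed a formal perturbation theory for the scattering data. They found that a perturbed soliton leaves behind a long shelf of height $O(\epsilon)$. See [AD] for further asymptotics and numerical comparisons.

The published rigorous results on slowly perturbed KdV solitons that we know concern data near one soliton [Ho, Mu, WH]. On the circle there are averaging theorems with random forcing [KP] or for typical data [Hu]. Our aim is to justify these predictions on the line for arbitrary data in $L^2$.

We first describe the spectral data. For real $p\in L^2$, let $-\beta_j(p)^2$, with $\beta_1>\beta_2>\dots$, be the negative eigenvalues of $\mathcal L_p=-\partial_x^2+p$. For $\operatorname{Im}z>0$ let $\kappa=\sqrt{-z}$ with $\operatorname{Re}\kappa>0$, and put
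$$N(z;p)=-2\kappa\log{\det}_2(1+\mathcal K),\qquad \mathcal K=(\kappa^2-\partial_x^2)^{-1/2}\,p\,(\kappa^2-\partial_x^2)^{-1/2},$$
with the branch that vanishes as $z\to-\infty$. By Proposition 3.1 there is a unique finite even measure $\mu_p$ such that
$$N(z;p)=\sum_jN_{\beta_j}(z)+\int\frac{d\mu_p(\xi)}{\xi^2-4z},\qquad N_\beta(z)=\int_0^\beta\frac{4a^2\,da}{-a^2-z},\tag{1.3}$$
$$\|p\|_{L^2}^2=\tfrac{16}3\sum_j\beta_j^3+\mu_p(\mathbb R).\tag{1.4}$$
For Schwartz $p$ with reflection coefficient $r$ one has $d\mu_p=-\frac{\xi^2}{2\pi}\log(1-|r(\xi/2)|^2)\,d\xi$, and (1.4) is the trace formula of [ZF]. Given $\phi$, we set
$$\beta_j(\tau)=B_\tau(\beta_j(\phi)),\qquad \mu^\tau=e^{-2\tau|\xi|^{2\alpha}}\mu_\phi,\qquad \mathcal E(\tau)=\tfrac{16}3\sum_j\beta_j(\tau)^3+\mu^\tau(\mathbb R).$$

**Theorem 1.1.** *Assume $0<\alpha\le1$.*

*(a) Let $R,\tau_0>0$, and let $f\in C_c(\mathbb R\setminus\{0\})$ be even. Then, as $\epsilon\to0$,*
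$$\sup_j|\beta_j(S_t^\epsilon\phi)-\beta_j(\epsilon t)|\to0,\qquad \int f\,d\mu_{S_t^\epsilon\phi}-\int f\,d\mu^{\epsilon t}\to0,$$
*uniformly for $\|\phi\|_{L^2}\le R$ and $0\le t\le\tau_0/\epsilon$. Here $\beta_j=0$ if there are fewer than $j$ eigenvalues.*

*(b) For every $\phi\in L^2$,*
$$\lim_{\epsilon\to0}\ \sup_{t\ge0}\big|\,\|S_t^\epsilon\phi\|_{L^2}^2-\mathcal E(\epsilon t)\big|=0.$$

Part (a) is an averaging principle with no exceptional set of data and no compactness assumption. The next theorem describes the solution itself.

**Theorem 1.2.** *Assume $0<\alpha\le1$ and $\phi\in L^2$. Let $\epsilon_n\to0$, $t_n\to\infty$ and $\epsilon_nt_n\to\tau\in[0,\infty)$. Put $u_n=S_{t_n}^{\epsilon_n}\phi$ and $v_j=4\int_0^1\beta_j(\tau s)^2ds$. There are points $x_{j,n}$ with $x_{j,n}/t_n\to v_j$ such that the following hold.*

*(i) For every $c>0$ different from the $v_j$,*
$$\Big\|u_n-\sum_{v_j>c}Q_{\beta_j(\tau)}(\cdot-x_{j,n})\Big\|_{L^2(x>ct_n)}\to0.$$

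*(ii) If $|x_n-x_{j,n}|\to\infty$ for every $j$, then $u_n(\cdot+x_n)\rightharpoonup0$ in $L^2$.*

*(iii) For $\chi\in C_c(\mathbb R)$ and every real, even, continuous $f$ with a finite limit at infinity,*
$$\int\chi\Big(\frac x{t_n}\Big)|f(D)u_n|^2dx\to\sum_j\chi(v_j)\|f(D)Q_{\beta_j(\tau)}\|_{L^2}^2+\int\chi(-3\xi^2)f(\xi)^2d\mu^\tau(\xi).$$

Bounded times are covered by [GW]. If $\epsilon t\to\infty$, the solution tends to zero by Theorem 1.1(b). So these results describe the inviscid limit in every range of times.

The shelf carries no energy in the limit, but it carries the mass lost by the solitons. Let $Y_j(\tau)=4\int_0^\tau\beta_j(\tau')^2d\tau'$, and define $\tilde\beta_j$ by $\tilde\beta_j(Y_j(\tau))=\beta_j(\tau)$.

**Theorem 1.3.** *Assume $0<\alpha\le1$, $\phi\in L^1\cap L^2$ and $\tau>0$. As $\epsilon\to0$,*
$$\epsilon^{-1}(S^\epsilon_{\tau/\epsilon}\phi)(y/\epsilon)\to\Big(\int\phi\Big)\delta_0+\partial_y\Psi\quad\text{in }\mathcal D'(\mathbb R),$$
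*where $\Psi\in L^1$ is given by*
$$\Psi(y)=4\sum_{Y_j(\tau)>y}\tilde\beta_j(y)\quad(y>0),\qquad \Psi(y)=\int_{3\xi^2\tau>|y|}e^{-\frac23|y||\xi|^{2\alpha-2}}\frac{d\mu_\phi(\xi)}{\xi^2}\quad(y<0).$$
*In particular, on $y>0$ the limit equals*
$$-\sum_j\Big(4\beta_j(\tau)\,\delta_{Y_j(\tau)}+c_\alpha\tilde\beta_j(y)^{2\alpha-1}1_{y<Y_j(\tau)}\Big).\tag{1.5}$$
*If $\mathcal L_\phi$ has a negative eigenvalue, then the number of negative eigenvalues of the Lax operator at time $\tau/\epsilon$ tends to infinity.*

**Remark 1.4.** For $\alpha=1$, the shelf of the $j$-th soliton is $-\frac8{15}\epsilon\beta_j(\phi)e^{-2\epsilon x/15}$, in the weak sense of Theorem 1.3. We obtain no rates of convergence. The solitons are located only up to $o(t)$, and the phase of the radiation is not described.

Inverse scattering asymptotics for KdV [ES, DVZ] require spatial decay, whereas we control only the $L^2$ norm up to time $1/\epsilon$. We therefore average the translates of the solution over space and time. This produces a measure invariant under translations and under the KdV flow, and we show that every such measure of finite energy is carried by single solitons. The averaged densities, fluxes and dissipation rates of the KdV conservation laws can then be computed. They are Cauchy transforms in $z$, and Stieltjes inversion gives two decoupled transport equations.

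Several tools come from earlier work. The conserved density is that of the Gardner transform [MGK], and our use of the perturbation determinant follows Killip and Vişan [KV]. The positivity in Section 3 is a form of the sum rules of [DK, KS]. The reduction to a rigidity theorem is in the spirit of Martel and Merle [MM], and reflectionless limit points are the theme of Remling [Re]. Averaging modulo translations is related to [MuV], and the measure $W$ of Section 5 is a Wigner measure [Ge, LP].

Section 2 contains the notation, and Section 3 the balance law. Invariant measures are classified in Section 4. The transport equations are derived in Section 5, and the theorems are proved in Section 6.

## 2 Notation and Definitions

We write $\|\cdot\|$ for the $L^2$ norm, $D=-i\partial_x$, $\Lambda=|D|^{2\alpha}$, $\langle f,g\rangle=\int fg$, $\hat p(\xi)=\int e^{-ix\xi}p\,dx$ and $T_ap=p(\cdot+a)$. A *soliton* is a function $T_aQ_\beta$ with $\beta>0$.

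Fix $R>0$. Let $X$ be the closed ball of radius $R$ in real $L^2$ with the weak topology, and let $X^*=X\setminus\{0\}$. The space $X$ is compact and metrizable, and its Borel sets are those of the norm topology. We put
$$\omega(p)=\int e^{-2|x|}p^2dx,\qquad\text{so that}\qquad\int\omega(T_ap)\,da=\|p\|^2.$$
The function $\omega$ is lower semicontinuous and positive on $X^*$.

For each $\epsilon\in[0,1]$, equation (1.1) is globally well-posed in $L^2$ [Bo, GW]. Data in $H^\infty$ give solutions in $H^\infty$, and
$$\|u(t)\|^2+2\epsilon\int_0^t\|\Lambda^{1/2}u\|^2dt'\le\|\phi\|^2,\tag{2.1}$$
with equality for $\epsilon=0$. We also use Zhou's theorem [Zh]: a distributional solution of KdV in $C([0,T];L^2(\mathbb R))$ is determined by its initial value.

Let $z\in\mathbb C_+$, and write $\kappa=\rho-ik$ with $\rho,k>0$. Let $\psi_\pm$ be the solutions of $\mathcal L_p\psi=z\psi$ that are square integrable at $\pm\infty$. The Weyl functions $m_\pm=\pm\psi_\pm'/\psi_\pm$ are analytic in $z$ and have positive imaginary part. The diagonal Green's function is $g=-1/(m_++m_-)$, and $g'=(m_+-m_-)g$. We set
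$$m=m_+,\qquad w_\pm=m_\pm+\kappa,\qquad w=w_+,\qquad\gamma=1-2\kappa g.$$
Then
$$\pm w_\pm'-2\kappa w_\pm+w_\pm^2=p,\qquad(-\partial_x+2m)\gamma=2w.\tag{2.2}$$
Constants may depend on $R$ and, locally uniformly, on $z$. The letter $E$ denotes a function $Ce^{-c|x|}$ that may change from line to line.

**Lemma 2.1.** *For each $x$, the maps $p\mapsto m_\pm(x;p)$ are continuous on $X$. For $p\in X$,*
$$|m_\pm|+1/\operatorname{Im}m_\pm\le C,\qquad|w_\pm|+|\gamma|\le E*|p|.$$
*The maps $p\mapsto w\in H^1$ and $p\mapsto\gamma\in H^2$ are Lipschitz for the $L^2$ norm. The operators $\pm\partial_x+2m:H^1\to L^2$ are invertible, and their inverses map $H^1$ to $H^2$ with norm at most $C$.*

*Proof.* Let $p_n\rightharpoonup p$ and $z_n\to z$. Normalize the solutions $\psi_+=\psi_n$ by $|\psi_n(0)|^2+|\psi_n'(0)|^2=1$. They are bounded in $H^2_{loc}$, and
$$\operatorname{Im}z_n\int_0^\infty|\psi_n|^2=\operatorname{Im}(\bar\psi_n\psi_n')(0)\le1.$$
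A subsequence therefore converges in $C^1_{loc}$ to a nonzero solution for $p$ that lies in $L^2(0,\infty)$. This proves continuity. Since $X$ is compact and $m_+(x;p)=m_+(0;T_xp)$, the values of $m_+$ lie in a compact subset of $\mathbb C_+$.

The function $Y=|\psi_+|^2\operatorname{Im}m$ satisfies $Y'=-(\operatorname{Im}z/\operatorname{Im}m)Y$. Hence $|\psi_+(y)/\psi_+(x)|\le E(y-x)$ for $y\ge x$. So $\partial_x+2m$ has an inverse with the exponentially decaying kernel $-1_{y>x}\psi_+(y)^2/\psi_+(x)^2$, and the transposed kernel inverts $-\partial_x+2m$. For two potentials, (2.2) gives
$$(w-\tilde w)(x)=-\int_x^\infty(p-\tilde p)(y)\frac{\psi_+\tilde\psi_+(y)}{\psi_+\tilde\psi_+(x)}\,dy.$$
Taking $\tilde p=0$ bounds $w$. The case of $m_-$ is symmetric, and $\gamma=(w_++w_-)/(m_++m_-)$. The statements about derivatives follow from (2.2). ∎

## 3 Spectral data and the balance law

Put $b=\operatorname{Im}m$ and $\Theta(b)=b-k-k\log(b/k)$, so that $0\le\Theta(b)\le C|w|^2$. The imaginary part of the Riccati equation is $b'=-2\rho k-2b\operatorname{Re}m$. Thus $\operatorname{Re}w=\rho(b-k)/b-b'/(2b)$, and
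$$\operatorname{Im}w^2=2\rho\,\frac{(b-k)^2}b-\partial_x\Theta(b).\tag{3.1}$$

**Proposition 3.1.** *For real $p\in L^2$ we have $N(z;p)=\int w^2dx$. There is a unique finite even measure $\mu_p$ satisfying (1.3). Moreover, (1.4) holds and $\mu_p(\{0\})=0$.*

*Proof.* For $p\in C_c^\infty$, the Jost–Pais formula [JP] states that $\det(1+\mathcal K)$ is the inverse transmission coefficient, which equals $\exp(-\int w)$. Also $\operatorname{tr}\mathcal K=\int p/(2\kappa)$, and $\int w^2=\int p+2\kappa\int w$ by (2.2). Hence
$${\det}_2(1+\mathcal K)=\exp\Big(-\frac1{2\kappa}\int w^2\Big).$$
This extends to $L^2$ by continuity. Deforming $p$ linearly to $0$ identifies the branch, so $N=\int w^2$. By (3.1), $\operatorname{Im}N\ge0$.

For real $\kappa>0$,
$$\|\mathcal K\|_{HS}^2=\frac1{2\pi\kappa}\int\frac{|\hat p|^2d\xi}{\xi^2+4\kappa^2}.\tag{3.2}$$
The series for $\log\det_2$ then shows that $N$ is real for large negative $z$, and that $-4zN\to\|p\|^2$ as $z\to-\infty$. Therefore
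$$N(z;p)=\int\frac{d\nu_p(\lambda)}{4(\lambda-z)},\qquad\nu_p\ge0,\qquad\nu_p(\mathbb R)=\|p\|^2.\tag{3.3}$$
The determinant is analytic off $[0,\infty)$ and real on $(-\infty,0)$. Its zeros are the eigenvalues, and they are simple [Si]. Its argument drops by $\pi$ at each zero, so on $\lambda<0$
$$d\nu_p=8\sqrt{|\lambda|}\ \#\{j:-\beta_j^2<\lambda\}\,d\lambda.\tag{3.4}$$
Let $\mu_p$ be the even measure whose image under $\lambda=\xi^2/4$ is $\nu_p|_{[0,\infty)}$. This gives (1.3) and (1.4).

Finally, let $z=i\delta$ with $\delta\downarrow0$. By (3.3), $4\kappa^2N\to\nu_p(\{0\})$, and hence
$$\delta^{3/2}\log|{\det}_2(1+\mathcal K)|\to\frac{\nu_p(\{0\})}{8\sqrt2}.$$
On the other hand, $\log|\det_2(1+\mathcal K)|\le\frac12\|\mathcal K\|_{HS}^2$ by [Si]. Since $|\xi^2-i\delta|\ge(\xi^2+\delta)/\sqrt2$, formula (3.2) and dominated convergence show that this bound is $o(\delta^{-3/2})$. So $\nu_p(\{0\})=0$. ∎

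For $p=Q_\beta$ we have $\psi_\pm=e^{\mp\kappa x}(\kappa\pm\beta\tanh\beta x)$ and $\|Q_\beta\|^2=\frac{16}3\beta^3$. It follows that
$$N(z;Q_\beta)=N_\beta(z),\qquad\gamma=\frac{Q_\beta}{2(\kappa^2-\beta^2)},\qquad\langle\Lambda Q_\beta,Q_\beta\rangle=8c_\alpha\beta^{3+2\alpha}.\tag{3.5}$$
Define the flux $J=-3w_x^2-3w^4+8\kappa w^3$. It is bounded in $L^1$ for $p\in X$.

**Proposition 3.2.** *Let $\phi\in X$, $0\le\epsilon\le1$ and $u(t)=S_t^\epsilon\phi$. Let $\chi(t,x)$ be smooth and bounded, with bounded derivatives. Then*
$$\Big[\int\chi w^2dx\Big]_{t=0}^{t=T}=\int_0^T\!\!\int\big((\chi_t+\chi_{xxx})w^2+\chi_xJ\big)dx\,dt-\epsilon\int_0^T\langle\Lambda u,\chi\gamma\rangle dt+\mathcal R,\tag{3.6}$$
*where $|\mathcal R|\le C\epsilon T\|\chi_x\|_{L_t^\infty W_x^{1,\infty}}$. In particular,*
$$|N(z;u(T))-N(z;\phi)|\le C\epsilon T.\tag{3.7}$$

*Proof.* By Lemma 2.1 we may assume $\phi\in H^\infty$. Differentiating (2.2) gives $(\partial_x+2m)w_t=u_t$. Gardner's identity reads
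$$(\partial_x+2m)\big(-w_{xxx}+6(w^2-2\kappa w)w_x\big)=-u_{xxx}+6uu_x.$$
Hence
$$w_t=-w_{xxx}+6(w^2-2\kappa w)w_x-\epsilon(\partial_x+2m)^{-1}\Lambda u,\tag{3.8}$$
and so
$$(w^2)_t+(w^2)_{xxx}+J_x=-2\epsilon w(\partial_x+2m)^{-1}\Lambda u.$$
We multiply by $\chi$ and transpose the inverse. By (2.2),
$$(-\partial_x+2m)^{-1}(2\chi w)=\chi\gamma+(-\partial_x+2m)^{-1}(\chi_x\gamma).$$
The last term has $H^2$ norm at most $C\|\chi_x\|_{W^{1,\infty}}$, and $\|\Lambda u\|_{H^{-2}}\le R$. This proves (3.6), and $\chi=1$ gives (3.7). ∎

**Lemma 3.3.** *For $\phi\in X$ and $0\le\epsilon\le1$,*
$$\sup_a\int_0^T\!\!\int_a^{a+1}u_x^2\,dx\,dt\le C(R,T).\tag{3.9}$$
*If $\epsilon_n\ge0$, $\epsilon_n\to0$ and $p_n\to p$ in $X$, then $S_t^{\epsilon_n}p_n\to S_tp$ in $X$ for each $t\ge0$.*

*Proof.* We follow Kato [Ka]. For smooth solutions and $\zeta=\tanh(x-a)$,
$$\frac d{dt}\int\zeta u^2+3\int\zeta'u_x^2=\int\zeta'''u^2-4\int\zeta'u^3-2\epsilon\langle\Lambda u,\zeta u\rangle.$$
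The cubic term is at most $4R^2\|\sqrt{\zeta'}u\|_\infty\le\int\zeta'u_x^2+C$. The last term is at most $C\epsilon\|u\|_{H^\alpha}^2$, whose time integral is bounded by (2.1). This gives (3.9).

By (3.9) and the equation, a subsequence of $S_t^{\epsilon_n}p_n$ converges in $C([0,T];X)$ and in $L^2_{loc}(dx\,dt)$. The limit $u$ is a distributional solution of KdV with datum $p$. By Lemma 2.1 and (2.2), we may pass to the limit in (3.6) for $\chi=\chi(x)\in C_c^\infty$. Letting $\chi\to1$ shows that $N(z;u(t))$ is constant, so $\|u(t)\|$ is constant by (3.3). Thus $u\in C([0,T];L^2)$, and Zhou's theorem gives $u(t)=S_tp$. ∎

## 4 Invariant measures for the KdV equation

The aim of this section is the following rigidity result.

**Proposition 4.1.** *Let $M$ be a Radon measure on $X^*$ with $\int\omega\,dM<\infty$. If $M$ is invariant under all $T_a$ and all $S_t$, $t\ge0$, then $M$ is carried by the set of solitons.*

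We need a reflection coefficient for $L^2$ potentials. Put
$$H(z;p)=\frac1{2\kappa}\Big(w(0)-\int_0^\infty w^2dx\Big).$$
By (3.1),
$$\operatorname{Im}\int_0^\infty w^2dx\ge\Theta(b(0))\ge0.\tag{4.1}$$
Hence $H$, like $m_\pm(0)$, has finite boundary values almost everywhere. The boundary values of $m_++m_-$ are nonzero almost everywhere. For almost every $k>0$ we may therefore define
$$r(k;p)=e^{\bar H-H}\,\frac{\overline{m_+}+m_-}{m_++m_-}\bigg|_{x=0,\ z=k^2+i0},\qquad|r|\le1.$$
For $f\in L^1(0,\infty)$, the function $p\mapsto\int rf\,dk$ is a pointwise limit of norm-continuous functions, so it is Borel.

**Lemma 4.2.** *For $p\in L^2$, $t\ge0$ and $a\in\mathbb R$, there is $d\in\mathbb R$ such that*
$$r(k;T_aS_tp)=e^{i(2ka+8k^3t-d/k)}\,r(k;p)\quad\text{for a.e. }k>0.$$

*Proof.* First let $p\in H^\infty$, and let $u$ be the KdV solution. The Lax system
$$\psi_{xx}=(u-z)\psi,\qquad\psi_t=(2u+4z)\psi_x-u_x\psi\tag{4.2}$$
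is compatible. Let $U(z)$ be the matrix that carries $(\psi,\psi_x)$ from the point $(x,t)=(0,0)$ to $(a,t)$. It is entire, real for real $z$, and has determinant one.

Define $V$ by $V_x=u$, $V_t=3u^2-u_{xx}$ and $V(0,0)=0$. We claim that
$$\psi=\exp\Big(-\kappa x+4\kappa^3t-\frac V{2\kappa}+H(z;T_xu(t))\Big)$$
solves (4.2). Indeed, $\psi_x/\psi=m$ by (2.2). Equation (3.8) with $\epsilon=0$ says that $m_t=\partial_x((2u+4z)m-u_x)$. So $\psi_t/\psi-(2u+4z)m+u_x$ is independent of $x$, and it tends to $0$ as $x\to+\infty$. This proves the claim.

Put $p_1=T_aS_tp$ and $d=V(a,t)$, and let $f_+=e^H(1,m_+(0))^T$ and $f_-=(1,-m_-(0))^T$. Then
$$Uf_+(p)=e^{\theta}f_+(p_1),\qquad Uf_-(p)\parallel f_-(p_1),\qquad\theta=-\kappa a+4\kappa^3t-\frac d{2\kappa}.\tag{4.3}$$
The second relation follows from the first by the symmetry $(x,t)\to(-x,-t)$.

We next bound $d$ and $U$ in terms of $\|p\|$, $a$, $t$ and $|z|$. For $\zeta\in C_c^\infty$ with integral one, $\frac d{dt}\int\zeta V=\int(3\zeta u^2-\zeta''u)$ is bounded. Since $V_x=u$, the function $V$ is locally bounded. By (3.9), we can choose $x_0\in[0,1]$ with $\int_0^t(u^2+u_x^2)(x_0,t')\,dt'\le C$. We join $(0,0)$ to $(a,t)$ through $(x_0,0)$ and $(x_0,t)$. On the horizontal segments Gronwall's inequality applies directly. On the vertical segment we use the unknowns $\psi$ and $\psi_x-V\psi$, for which
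$$(\psi_x-V\psi)_t=u_x\psi_x+\big((2u+4z)(u-z)-3u^2\big)\psi-V\psi_t.$$
The term $u_{xx}$ has cancelled. All coefficients are therefore bounded in $L^1_t$, and the bound for $U$ follows.

For general $p$, approximate by $H^\infty$ data and apply Montel's theorem. This gives a real number $d$ and an entire matrix $U$, real on $\mathbb R$ with determinant one, for which (4.3) holds in $\mathbb C_+$. Now let $z\to k^2+i0$, so that $\kappa\to-ik$. Since $r=\det(\overline{f_+},f_-)/\det(f_+,f_-)$ and $U(k^2)$ is real, we get $r(k;p_1)=e^{\theta-\bar\theta}r(k;p)$. ∎

**Lemma 4.3.** *(a) If $\mu_p$ is singular with respect to Lebesgue measure, then $r(\cdot;p)=0$ a.e.*

*(b) Suppose $r(\cdot;p)=0$ a.e. If $\mathcal L_p$ has no negative eigenvalue, then $p=0$. If it has exactly one, then $p$ is a soliton.*

*Proof.* (a) By (2.2), $w_+^2-w_-^2=\partial_x\big(2\kappa\log(2\kappa g)-w_+-w_-\big)$. Therefore
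$$N=\int_0^\infty w_+^2+\int_{-\infty}^0w_-^2+\big(2\kappa\log(2\kappa g)-w_+-w_-\big)(0).$$
We take imaginary parts, use (4.1) and its analogue for $w_-$, and pass to the boundary. For almost every $k$ this gives
$$\operatorname{Im}N(k^2+i0)\ge k\log\frac{|m_++m_-|^2}{4\operatorname{Im}m_+\operatorname{Im}m_-}=-k\log(1-|r|^2).$$
The left side vanishes almost everywhere if $\mu_p$ is singular.

(b) By Lemma 4.2, $r(\cdot;T_xp)=0$ for each $x$. Thus $\arg g(x;\lambda+i0)=\pi/2$ for a.e. $\lambda>0$. On $\lambda<0$, the function $g(x;\cdot)$ is real, positive below the spectrum, and increasing between its poles. A Herglotz function is determined by its boundary argument up to a positive factor, and $2\kappa g\to1$ as $z\to-\infty$.

If there is no negative eigenvalue, it follows that $2\kappa g=1$. Then $w=0$ and $p=0$ by (2.2).

Suppose there is one eigenvalue $-\beta^2$, with normalized eigenfunction $\psi_1>0$. Then $2\kappa g=(\lambda(x)-z)/(-\beta^2-z)$ for some $\lambda(x)\in(-\beta^2,0]$. Comparing residues gives
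$$2\kappa g=1+\frac{2\beta\psi_1^2}{\kappa^2-\beta^2}.$$
As a product of two solutions, $g$ satisfies $(g''-2pg)'=(2p+4\kappa^2)g'$. Multiplying by $2\kappa(\kappa^2-\beta^2)$ and comparing the coefficients of $\kappa^2$, we find $p=-4\beta\psi_1^2$. Hence $\psi_1''=\beta^2\psi_1-4\beta\psi_1^3$. So $\psi_1=\sqrt{\beta/2}\operatorname{sech}\beta(x+a)$ and $p=T_aQ_\beta$. ∎

If $\mathcal L_p$ has at least two negative eigenvalues, let $\lambda_1<\lambda_2$ be the lowest two, with normalized eigenfunctions $\psi_1,\psi_2$. Put
$$I(p)=\iint_{x>y}\psi_1(x)^2\psi_2(y)^2\,dx\,dy\in[0,1].$$
Otherwise put $I(p)=0$. The function $I$ is Borel and translation invariant.

**Lemma 4.4.** *If $\mathcal L_p$ has at least two negative eigenvalues, then $I(S_tp)>I(p)$ for $t>0$.*

*Proof.* The eigenvalues are conserved, by (3.7). For smooth solutions the normalized eigenfunctions solve (4.2). Hence $(\psi_i^2)_t+(j_i)_x=0$, where $j_i=(2u-8\lambda_i)\psi_i^2-4\psi_i'^2$. The Wronskian $A=\psi_1'\psi_2-\psi_1\psi_2'$ satisfies $A'=(\lambda_2-\lambda_1)\psi_1\psi_2$. Therefore
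$$\frac{dI}{dt}=\int(j_1\psi_2^2-j_2\psi_1^2)=8(\lambda_2-\lambda_1)\int\psi_1^2\psi_2^2-4\int A(\psi_1\psi_2)'=12(\lambda_2-\lambda_1)\int\psi_1^2\psi_2^2.$$
Simple isolated eigenvalues and their eigenfunctions depend continuously on $p\in L^2$. So the integrated identity extends to $L^2$ solutions, and its right side is positive. ∎

*Proof of Proposition 4.1.* For Borel $f\ge0$, translation invariance and Tonelli's theorem give
$$\int f\,dM=\int\Big(\int f(T_ap)\,da\Big)\frac{\omega(p)}{\|p\|^2}\,dM(p).$$
Let $F\ge0$ be bounded, Borel and translation invariant. Since $\|S_tp\|=\|p\|$, the functions $F(S_tp)\omega(p)$ and $F(S_tp)\omega(S_tp)$ have the same integral over each translation orbit. Using also the invariance under $S_t$, we obtain
$$\int F(S_tp)\,\omega(p)\,dM=\int F(p)\,\omega(p)\,dM.\tag{4.4}$$
Taking $F=I$ and using Lemma 4.4, we see that $M$-almost every $\mathcal L_p$ has at most one negative eigenvalue.

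Next, for $f\in L^1(0,\infty)$ take
$$F(p)=\sup_{a,d\in\mathbb R}\Big|\int_0^\infty r(k;p)f(k)e^{i(ak+d/k)}dk\Big|.$$
It is Borel, since rational $a,d$ suffice. It is translation invariant by Lemma 4.2.

We claim that $F(S_tp)\to0$ as $t\to\infty$. On an interval $[k_1,k_2]\subset(0,\infty)$, consider the phase $8tk^3+ak+d/k$. If $|d|\le4tk_1^4$, its third derivative is at least $24t$. Otherwise its fourth derivative has modulus at least $ct$. By van der Corput's lemma, the integral of the corresponding exponential over $[k_1,k_2]$ is $O(t^{-1/4})$, uniformly in $a,d$. Approximating $rf$ in $L^1$ by step functions and using Lemma 4.2 proves the claim.

By (4.4) and dominated convergence, $F=0$ almost everywhere. Letting $f$ run through a countable dense set, we get $r(\cdot;p)=0$ for $M$-almost every $p$. Lemma 4.3(b) completes the proof. ∎

## 5 The transport equations

In this section $\phi_n\in X$, $\epsilon_n\to0$, $t_n\to\infty$ and $\epsilon_nt_n\to\tau<\infty$. We put $u_n(s)=S^{\epsilon_n}_{st_n}\phi_n$ for $0\le s\le1$. The macroscopic position is $y=h_nx$, where $h_n=\iota/t_n$ and $\iota\in\{0,1\}$. The choice $\iota=0$ ignores position and will be used for Theorem 1.1. Let $\sigma$ be either Lebesgue measure on $[0,1]$ or $\delta_1$. For $\chi\in C_c^\infty([0,1]\times\mathbb R)$ we abbreviate
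$$\iint\chi\,G=\int\!\!\int\chi(s,h_nx)\,G(s,x)\,dx\,\sigma(ds).$$

We associate two limit measures with $u_n$. First, define $M_n$ on $[0,1]\times\mathbb R\times X^*$ by
$$\int F\,dM_n=\int\!\!\int F(s,h_nx,T_xu_n(s))\,dx\,\sigma(ds).$$
Since $\int\omega\,dM_n\le R^2$, a subsequence converges vaguely to a Radon measure $M$. It is invariant under $p\mapsto T_ap$, because $h_na\to0$. By lower semicontinuity, $\int\langle E,p^2\rangle dM\le R^2\|E\|_{L^1}$, and the $s$-marginal of $\omega M$ is at most $R^2\sigma$.

Second, let $\overline{\mathbb R}=\mathbb R\cup\{\infty\}$. For $A\in C(\overline{\mathbb R})$, the commutator $[\chi(s,h_n\cdot),A(D)]$ tends to $0$ in operator norm. By the usual construction [Ge, LP], along a subsequence there is a measure $W\ge0$ on $[0,1]\times\mathbb R\times\overline{\mathbb R}$ such that
$$\iint\chi\;A_1(D)u_n\;A_2(D)u_n\to\int\chi(s,y)A_1(\xi)A_2(-\xi)\,dW\qquad\text{for }A_1,A_2\in C(\overline{\mathbb R}).\tag{5.1}$$
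It is even in $\xi$, and its $s$-marginal is at most $R^2\sigma$.

Suppose that $M$ is carried by solitons. By translation invariance, $M$ is the image of a product $\Pi(ds,dy,d\beta)\,da$ under $(\beta,a)\mapsto T_aQ_\beta$. Here $\beta$ is bounded on the support of $\Pi$, and $\int\beta^3d\Pi<\infty$. We then define a finite signed measure $P$, the radiation, by
$$W|_{\xi\in\mathbb R}=P+\int_\beta\Pi(ds,dy,d\beta)\,|\hat Q_\beta(\xi)|^2\frac{d\xi}{2\pi}.\tag{5.2}$$
We also write
$$\langle\chi;P,\Pi\rangle_z=\int\frac{\chi\,dP}{\xi^2-4z}+\int\chi N_\beta(z)\,d\Pi.$$
Fix an even $\eta_0\in C_c^\infty$ with $0\le\eta_0\le1$ and $\eta_0=1$ on $[-1,1]$, and let $\Lambda_L=\Lambda\,\eta_0(D/L)$.

**Lemma 5.1.** *If $M$ is carried by solitons, then the functions $w,J,\gamma$ associated with $u_n(s)$ satisfy*
$$\iint\chi w^2\to\langle\chi;P,\Pi\rangle_z,\tag{5.3}$$
$$\iint\chi J\to-3\int\frac{\xi^2\chi\,dP}{\xi^2-4z}+\int4\beta^2\chi N_\beta\,d\Pi-3\int_{\xi=\infty}\chi\,dW,\tag{5.4}$$
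$$\iint\chi\gamma\Lambda_Lu_n\to\int\frac{2|\xi|^{2\alpha}\eta_0(\xi/L)\chi\,dP}{\xi^2-4z}+\int\chi\frac{\langle\Lambda_LQ_\beta,Q_\beta\rangle}{2(\kappa^2-\beta^2)}\,d\Pi.\tag{5.5}$$

*Proof.* Call a continuous function $F$ on $X$ *of higher order* if $|F(p)|\le G(p)\langle E,p^2\rangle$ for some continuous $G$ with $G(0)=0$. For such $F$ we have $\int\chi F\,dM_n\to\int\chi F\,dM$. Indeed, the set $\{G\ge\delta\}$ is compact in $X^*$, and its complement contributes $O(\delta)$.

For $p\in X$, let $\ell=(\partial_x-2\kappa)^{-1}p$ and $\gamma_1=2(4\kappa^2-\partial_x^2)^{-1}p$ be the linear parts of $w$ and $\gamma$. Put $e=w-\ell$ and $\gamma_2=\gamma-\gamma_1$. By (2.2),
$$e'=2\kappa e-w^2,\qquad(-\partial_x-2\kappa)\gamma_2=2e-2w\gamma.$$
By Lemma 2.1, each of $|w|^2$, $|\ell|^2$, $|e|$, $|e'|$ and $|\gamma_2|$ is at most $E*p^2$. The values at $x=0$ of $w,\ell,e,e',\gamma_2$ and $\Lambda_Lp$ are continuous on $X$ and vanish at $p=0$. Direct computation gives
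$$w^2=\ell^2+e(w+\ell),\qquad\gamma\Lambda_Lp=\gamma_1\Lambda_Lp+\gamma_2\Lambda_Lp,$$
$$J=-3\ell'^2+\big(12\kappa we'+3e'^2-3w^4+8\kappa w^3\big)+\partial_x(2w^3-12\kappa we).$$
In each formula the first term is quadratic, and its limit is given by (5.1). The second term, evaluated at $x=0$, is of higher order. The exact derivative in $J$ contributes $O(h_n)$.

On the orbit of $Q_\beta$, the higher order term integrates to the full expression at $Q_\beta$ minus its quadratic part. This subtraction is the one made in (5.2). The full expressions are given by (3.5) and by $\int J\,dx=4\beta^2N_\beta$. The latter holds because $Q_\beta$ travels with speed $4\beta^2$, so that $J=4\beta^2w^2-(w^2)_{xx}$. ∎

Let $P_0$ be a finite even measure on $\mathbb R$. Let $\Pi_0$ be a measure on a bounded subset of $(0,\infty)$ with $\int\beta^3d\Pi_0<\infty$. We assume that for all $z\in\mathbb C_+$ and $\chi\in C_c^\infty(\mathbb R)$,
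$$\int\chi(h_nx)\,w(x;\phi_n)^2dx\to\chi(0)N^0(z),\qquad N^0(z)=\int\frac{dP_0}{\xi^2-4z}+\int N_\beta\,d\Pi_0.\tag{5.6}$$
Define measures $P_s$ and $\Pi_s$ by
$$\int f\,dP_s=\int f(-3\iota\xi^2s,\xi)\,e^{-2\tau s|\xi|^{2\alpha}}dP_0,\qquad\int f\,d\Pi_s=\int f\Big(4\iota\!\int_0^s\!B_{\tau s'}(\beta)^2ds',B_{\tau s}(\beta)\Big)d\Pi_0.$$

**Proposition 5.2.** *Assume (5.6), and let $\sigma$ be Lebesgue measure. Then $M$ is carried by solitons, $P=P_s\,ds$ and $\Pi=\Pi_s\,ds$. Moreover, for $\chi\in C_c^\infty(\mathbb R)$,*
$$\int\chi(h_nx)\,w(x;u_n(1))^2dx\to\langle\chi;P_1,\Pi_1\rangle_z.\tag{5.7}$$

*Proof.* **Step 1: invariance.** Let $0\le\chi\in C_c((0,1)\times\mathbb R)$, $F\in C_c(X^*)$ and $t\ge0$. For large $n$,
$$\int\chi(s,y)F(S_t^{\epsilon_n}p)\,dM_n=\int\chi(s-t/t_n,y)F(p)\,dM_n.$$
By Lemma 3.3 and compactness, $S_t$ is continuous on $X$ and $S_t^{\epsilon_n}\to S_t$ uniformly. Since $S_t0=0$, the functions $F\circ S_t^{\epsilon_n}$ vanish on a fixed neighborhood of $0$ for large $n$. Passing to the limit, we find that the $p$-marginal of $\chi M$ is invariant under $S_t$. By Proposition 4.1, $M$ is carried by solitons.

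**Step 2: the limit of the balance law.** Apply (3.6) with $T=t_n$ and the test function $\chi(t/t_n,h_nx)$. The remainder and the term $\chi_{xxx}$ tend to $0$. For $L\ge1$ we have $\|(\Lambda-\Lambda_L)u\|_{H^{-2}}\le L^{-1}\|\Lambda^{1/2}u\|$. By (2.1), replacing $\Lambda$ by $\Lambda_L$ therefore costs at most $CL^{-1}(\epsilon_nt_n)^{1/2}$.

We let $n\to\infty$ using Lemma 5.1, and then let $L\to\infty$. Since $\partial_\beta N_\beta=4\beta^2/(\kappa^2-\beta^2)$, formula (3.5) gives
$$\begin{aligned}\lim_n\int\chi(1,h_nx)\,w(x;u_n(1))^2dx={}&\chi(0,0)N^0(z)+\int\frac{\chi_s-3\iota\xi^2\chi_y-2\tau|\xi|^{2\alpha}\chi}{\xi^2-4z}\,dP\\&+\int\big((\chi_s+4\iota\beta^2\chi_y)N_\beta-\tau c_\alpha\beta^{1+2\alpha}\chi\,\partial_\beta N_\beta\big)d\Pi\\&-3\iota\int_{\xi=\infty}\chi_y\,dW.\end{aligned}\tag{5.8}$$

**Step 3: inversion.** Take $\chi$ real with $\chi(1,\cdot)=0$, so that the right side of (5.8) vanishes for all $z\in\mathbb C_+$. It is the sum of the last term, which is independent of $z$, and the Cauchy transform of a real measure in $\lambda$ that integrates $(1+|\lambda|)^{-1}$. Letting $z\to i\infty$ shows that the last term is zero. Since $W$ does not charge $s=1$, this is then true for every $\chi$.

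By Stieltjes inversion, the measure in $\lambda$ is zero. The terms containing $P_0$ and $P$ live on $\lambda=\xi^2/4\ge0$. Hence, for even $f\in C_c(\mathbb R)$,
$$\chi(0,0)\int f\,dP_0+\int f\,\big(\chi_s-3\iota\xi^2\chi_y-2\tau|\xi|^{2\alpha}\chi\big)dP=0.\tag{5.9}$$
The remaining terms live on $\lambda=-a^2<0$. For $G\in C_c^1(0,\infty)$, we test them against $G'(a)/(4a^2)$. This replaces $N_\beta$ by $G(\beta)$ and $\partial_\beta N_\beta$ by $G'(\beta)$, so
$$\chi(0,0)\int G\,d\Pi_0+\int\big((\chi_s+4\iota\beta^2\chi_y)G-\tau c_\alpha\beta^{1+2\alpha}\chi G'\big)d\Pi=0.\tag{5.10}$$

Equations (5.9) and (5.10) are linear transport equations, and $P_s\,ds$ and $\Pi_s\,ds$ solve them. Uniqueness follows by duality. One solves the adjoint equation along characteristics, with a compactly supported source and zero data at $s=1$, and approximates the solution by sums of products. In (5.10) this adjoint solution vanishes near $\beta=0$, because $\beta$ does not increase along characteristics. It can be cut off for large $\beta$, where the measures vanish.

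Thus $P=P_s\,ds$ and $\Pi=\Pi_s\,ds$. For general $\chi$, the two middle integrals in (5.8) then add up to $\int_0^1\frac d{ds}\langle\chi(s,\cdot);P_s,\Pi_s\rangle_z\,ds$, which gives (5.7). The limit does not depend on the subsequence. ∎

## 6 Limit Behavior

*Proof of Theorem 1.1.* (a) Consider sequences $\phi_n\in X$, $\epsilon_n\to0$ and $t_n\ge0$ with $\epsilon_nt_n\to\tau<\infty$. Let $N_n^\tau$ be the right side of (1.3) for $\phi_n$, with $\beta_j$ and $\mu$ replaced by $\beta_j(\tau)$ and $\mu^\tau$. We claim that
$$N(z;S_{t_n}^{\epsilon_n}\phi_n)-N_n^{\epsilon_nt_n}(z)\to0.\tag{6.1}$$

By (1.4), along a subsequence $\mu_{\phi_n}$ converges vaguely to some $\bar\mu$. Likewise $\frac{16}3\sum_j\beta_j^3\delta_{\beta_j}$ converges on $[0,\infty)$ to a measure $\frac{16}3\beta^3\Pi_0+a\delta_0$. Put $P_0=\bar\mu+a\delta_0$. As $\beta\to0$, we have $N_{B_\tau(\beta)}/(\frac{16}3\beta^3)\to-1/(4z)$, locally uniformly in $\tau$. Hence (5.6) holds with $\iota=0$, and
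$$N_n^{\epsilon_nt_n}\to\int\frac{e^{-2\tau|\xi|^{2\alpha}}dP_0}{\xi^2-4z}+\int N_{B_\tau(\beta)}\,d\Pi_0.$$
If $\tau>0$, then $t_n\to\infty$ and (6.1) follows from (5.7). If $\tau=0$, it follows from (3.7).

The two terms in (6.1) are Cauchy transforms of measures of bounded mass. So the difference of these measures tends to zero vaguely. On $\lambda>0$ this is the assertion about $\mu$. On $\lambda<0$, by (3.4), it says that the counting measures of the two sequences $(\beta_j)_j$ have the same vague limits on $(0,\infty)$. Both sequences are nonincreasing and are bounded by $Cj^{-1/3}$, by (1.4). Their difference therefore tends to $0$ uniformly in $j$.

(b) Let $\phi_n=\phi$ and $\epsilon_nt_n\to\tau<\infty$. By (3.3), $\|p\|^2\ge4\delta\operatorname{Im}N(i\delta;p)$ for all $\delta>0$. Using (6.1) and letting $\delta\to\infty$, we get
$$\liminf\|S_{t_n}^{\epsilon_n}\phi\|^2\ge\mathcal E(\tau).$$
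For $\tau=0$ the reverse inequality is (2.1). For $\tau>0$, we use (5.1) with $\iota=0$, together with (5.2) and Proposition 5.2:
$$\liminf2\epsilon_n\int_0^{t_n}\|\Lambda^{1/2}u\|^2dt\ge2\int_0^\tau\Big(\int|\xi|^{2\alpha}d\mu^{\tau'}+\sum_j\langle\Lambda Q_{\beta_j(\tau')},Q_{\beta_j(\tau')}\rangle\Big)d\tau'.$$
By (1.2) and (3.5), the right side equals $\mathcal E(0)-\mathcal E(\tau)$. So (2.1) gives $\limsup\|S_{t_n}^{\epsilon_n}\phi\|^2\le\mathcal E(\tau)$.

Thus the convergence is uniform for bounded $\epsilon t$. The norm is nonincreasing in $t$, and $\mathcal E(\tau)\to\mu_\phi(\{0\})=0$ as $\tau\to\infty$. Hence the convergence is uniform for all $t\ge0$. ∎

*Proof of Theorem 1.2.* Take $\iota=1$ and $\phi_n=\phi$. Then (5.6) holds with $P_0=\mu_\phi$ and $\Pi_0=\sum_j\delta_{\beta_j(\phi)}$. Since $B_\tau$ is strictly increasing, the $v_j$ are distinct. They can accumulate only at $0$.

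**Step 1.** We show that if $x_n/t_n\to y\in\mathbb R$ and $T_{x_n}u_n\rightharpoonup p\ne0$ along a subsequence, then $p$ is a soliton and $y$ is one of the $v_j$.

Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$ and $\chi=1$ near $y$. By (3.1),
$$\operatorname{Im}\int\chi(x/t_n)w^2dx=2\rho\int\chi(x/t_n)\frac{(b-k)^2}b\,dx+O(t_n^{-1}).$$
Fatou's lemma, Lemma 2.1 and (5.7) give $\operatorname{Im}N(z;p)\le\operatorname{Im}\langle\chi;P_1,\Pi_1\rangle_z$. Shrinking the support of $\chi$, we obtain for all $z\in\mathbb C_+$
$$\operatorname{Im}N(z;p)\le\operatorname{Im}\Big(\int_{-3\xi^2=y}\frac{d\mu^\tau}{\xi^2-4z}+\sum_{v_j=y}N_{\beta_j(\tau)}(z)\Big).$$
Both sides are Poisson integrals, so the same inequality holds for the corresponding measures. Hence $\mu_p$ is carried by at most two points. By (3.4), $\mathcal L_p$ has at most one negative eigenvalue, and none unless $y$ is one of the $v_j$. Lemma 4.3 proves the claim.

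**Step 2.** Now take $\sigma=\delta_1$ in the construction of $M$ and $W$. Every point $(y,p)$ in the support of $M$ arises as in Step 1, so $M$ is carried by solitons. Comparing (5.3) with (5.7) and inverting as in Proposition 5.2, we get $P=P_1$ and $\Pi=\Pi_1$.

By (5.2), the restriction of $W$ to finite $\xi$ has mass $\mathcal E(\tau)$. This equals $\lim\|u_n\|^2$ by Theorem 1.1(b). So $W$ has no mass at $\xi=\infty$, and no energy escapes to $y=\pm\infty$. The limits $M$ and $W$ do not depend on the subsequence, and (iii) follows from (5.1).

**Step 3.** The point $(v_j,Q_{\beta_j(\tau)})$ lies in the support of $M$. So there are $x_{j,n}$ with $x_{j,n}/t_n\to v_j$ and $T_{x_{j,n}}u_n\rightharpoonup Q_{\beta_j(\tau)}$. By Step 2,
$$\int_{x>ct_n}u_n^2\,dx\to\sum_{v_j>c}\|Q_{\beta_j(\tau)}\|^2.$$
Expanding the square of the norm in (i) and using the weak convergences proves (i).

For (ii), suppose that $T_{x_n}u_n\rightharpoonup p\neq0$ along a subsequence. Since no energy escapes, $x_n/t_n$ is bounded. By Step 1 we may assume $x_n/t_n\to v_j$ for some $j$. Then (i) and $|x_n-x_{j,n}|\to\infty$ give $p=0$, a contradiction. ∎

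*Proof of Theorem 1.3.* Let $t=\tau/\epsilon$ and $\zeta\in C_c^\infty(\mathbb R)$. Define $\zeta_a$ by
$$\hat\zeta_a(\xi)=\exp\big(-ia\epsilon^3\xi^3-a\epsilon^{1+2\alpha}|\xi|^{2\alpha}\big)\hat\zeta(\xi).$$
Duhamel's formula gives
$$\int\zeta(\epsilon x)u(t,x)\,dx=\int\zeta_t(\epsilon x)\phi(x)\,dx-3\epsilon\int_0^t\!\!\int\zeta'_{t-t'}(\epsilon x)\,u(t',x)^2dx\,dt'.$$
As $\epsilon\to0$, we have $\zeta_a\to\zeta$ in $W^{1,\infty}$, uniformly for $0\le a\le t$. The first term therefore tends to $\zeta(0)\int\phi$.

For the second term, apply Proposition 5.2 with $\iota=1$. By Theorem 1.1(b), $W$ again has no mass at $\xi=\infty$. So this term tends to
$$-3\int_0^\tau\Big(\tfrac{16}3\sum_j\beta_j(\tau')^3\zeta'(Y_j(\tau'))+\int\zeta'(-3\xi^2\tau')\,d\mu^{\tau'}(\xi)\Big)d\tau'.$$
We substitute $y=Y_j(\tau')$ in the first part and $y=-3\xi^2\tau'$ in the second, recalling that $\mu_\phi(\{0\})=0$. The result is $-\int\zeta'\Psi\,dy$. Formula (1.5) follows because $\tilde\beta_j'=-\frac14c_\alpha\tilde\beta_j^{2\alpha-1}$.

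Finally, suppose that $\mathcal L_\phi$ has a negative eigenvalue. Given $K$, choose nonzero real functions $f_1,\dots,f_K\in C_c^\infty(0,Y_1(\tau))$ with disjoint supports. The quadratic form of $\mathcal L_{u(t)}$ at $f_i(\epsilon x)$ equals
$$\epsilon\|f_i'\|^2+\int f_i(\epsilon x)^2u(t,x)\,dx.$$
By (1.5), this converges to a negative number. The min-max principle then gives at least $K$ negative eigenvalues for small $\epsilon$. ∎
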